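\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bv}{\bar v}
\newcommand{\en}{\mathsf{e}}

\title{Ground State Correlation Functions\\ of the $\mathfrak{gl}(N)$-Invariant Spin Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the infinite antiferromagnetic spin chain with $\mathfrak{gl}(N)$-invariant $R$-matrix. We prove that for every $N$ it has exactly one ground state, and we compute the reduced density matrix of this state on any number of sites. The answer is an explicit recursion over the number of sites, each step of which is a series of products of $R$-matrices. We also prove that the state of one half of the chain is the Gibbs state of Baxter's corner Hamiltonian. No hypothesis on Bethe roots or on analyticity in the thermodynamic limit is used.
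\end{abstract}

\section{Introduction}

The calculation of correlation functions is a central goal of the quantum inverse scattering method. For the spin-$\frac12$ chains related to $\mathfrak{gl}(2)$, the ground state expectation value of every local operator is known. It was written as a multiple integral by means of vertex operators and the quantum Knizhnik--Zamolodchikov (qKZ) equation \cite{JMMN,JM}. The same integrals were derived from the algebraic Bethe ansatz \cite{KMT}, and the condensation of Bethe roots needed there was proved in \cite{Koz}. A recursion over the number of sites was found in \cite{BJMST}.

Much less is known for $N>2$, even in the basic exchange model of Uimin and Sutherland \cite{Sut75,Uim}. Hutsalyuk, Liashyk, Pakuliak, Ragoucy and Slavnov \cite{H16} point to higher rank as an open problem. Their route to the correlation functions passes through actions on Bethe vectors, scalar products, form factors, and finally the form factor series. The first steps were carried out in \cite{H16,H17,H20,PRS}, and separation of variables gives further determinant formulas for finite chains \cite{GLR}. To our knowledge, the series has not been summed.

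Another route starts in infinite volume. Vertex operators give integral formulas for $q$-deformed models \cite{KY,Koy}, provided one accepts a hypothesis on the space of states. Reduced qKZ equations for the density matrix were obtained in \cite{BHN,KNR,RK}, and for $N=3$ they were solved on two and three sites \cite{BHN,RK}. These works take the zero temperature limit and its analytic properties for granted. Moreover, it was not known how to solve the equations on an arbitrary number of sites. J\"urgens and Boos \cite{JB} found two relations for the residues of the density matrix, and left open whether a recursion exists in higher rank. Finally, the uniqueness of the ground state was itself in question. The known results for critical chains of rank one use free fermions \cite{AM} or positive loop models \cite{DLM,Ryan}, and neither tool is available for $N>2$.

Here we solve these problems for all $N$. We show that the ground state is unique, derive the functional equations together with the required analyticity, and solve them on any number of sites. The recursion closes because we allow one site to carry an arbitrary exterior power of $\mathbb{C}^N$. The proofs also apply to $N=2$, but our concern is $N>2$. The ground state energy, which we need on the way, is the one found by Sutherland \cite{Sut75}.

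Several ingredients are classical. The normalization of the $R$-matrix comes from the inversion relations \cite{Bax,Str}, and we use fusion \cite{KRS} and local conserved charges \cite{Lus}. The corner Hamiltonian shifts the spectral parameter \cite{Bax,Tet,Tha}, which leads heuristically to qKZ equations \cite{JMN}. The idea of reconstructing the density matrix from its residues is taken from \cite{BJMST,JB}. What makes a proof possible is the following observation. The normalized monodromy matrix is bounded in a strip, uniformly in the length of the chain, and in a state of minimal energy it does not tend to zero. Operators inserted along it then obey a law of large numbers. The limits in this law are the analytically continued density matrices.

Section~\ref{S-Def} fixes the notation and Section~\ref{S-Res} states the results. In Section~\ref{S-Ex} we apply them to short segments. The proofs occupy Sections~\ref{S-Min}--\ref{S-Uniq}. Elementary identities for the $R$-matrices are checked in the appendix.

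\section{Definitions}\label{S-Def}

Let $N\ge2$, and place a copy of $V=\mathbb{C}^N$ at every site $j\in\mathbb{Z}$. We denote by $\cA$ the norm closure of the algebra of local operators and by $\tau$ the shift by one site to the right. The subalgebra of the sites $1,\dots,n$ is $\cA_n$, and that of all the sites $j\ge1$ is $\cA_+$. The Hamiltonian and the corner Hamiltonian are
\begin{gather*}
\cH=\sum_{j\in\mathbb{Z}}h_j,\qquad K_M=\sum_{j=1}^{M-1}j\,h_j,
\end{gather*}
where $h_j$ permutes the sites $j$ and $j+1$. A state $\omega$ on $\cA$ is a \emph{ground state} if $\omega(X^\dagger[\cH,X])\ge0$ for all local $X$. Every limit of ground states of finite chains has this property, whatever the boundary conditions are. We write $\dagger$ for Hermitian conjugation and $u^*$ for the complex conjugate of $u$.

We use three standard facts \cite[Sections 4.3, 5.3 and 6.2]{BR}.
\begin{itemize}\itemsep=0pt
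\item[(F1)] The ground states form a nonempty weak-$*$ compact convex set whose extreme points are pure. In the cyclic representation of a ground state, with cyclic vector $\Omega$, the dynamics is generated by an operator $\cH_\omega\ge0$ such that $\cH_\omega X\Omega=[\cH,X]\Omega$ for local $X$. Every unit vector in $\ker\cH_\omega$ defines a ground state.
\item[(F2)] The $\tau$-invariant states form a simplex. Hence its extreme points, the ergodic states, are linearly independent. In an ergodic state $M^{-1}\sum_{p=0}^{M-1}\tau^p(X)\Omega\to\omega(X)\Omega$.
\item[(F3)] Suppose that $e^{isK_M}Xe^{-isK_M}$ converges in norm to a continuous group $\sigma_s(X)$ for all $X\in\cA_+$. Then every limit point $\omega$ of the Gibbs states of $K_M$ at inverse temperature $\beta$ satisfies the KMS condition. That is, $is\mapsto\omega(\sigma_s(Y)X)$ extends to a bounded continuous function on $0\le\Re u\le\beta$, holomorphic inside, whose value at $\beta+is$ is $\omega(X\sigma_s(Y))$.
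\end{itemize}

\subsection{$R$-matrices and monodromy matrices}

The auxiliary spaces are $W_a=\Lambda^aV$, $0\le a\le N$. We put
\begin{gather*}
d_a=\dim W_a,\qquad m_a=\frac{a+1}2,\qquad b_a=\frac{a-1}2,
\end{gather*}
and omit the label $a$ when it is clear. Let $c_i^\dagger$, $c_i$ be the fermionic operators on $\bigoplus W_a$, and let $E_{ik}=|i\rangle\langle k|$ be the matrix units of $V$. The $R$-matrix on $W_a\otimes V$ is
\begin{gather*}
R^{(a)}(u)=u-b_a-\sum_{i,k}c_i^\dagger c_k\otimes E_{ki}.
\end{gather*}
In particular, $R^{(1)}(u)=u-P$, where $P$ is the permutation.

The superscript $t$ means transposition in $W_a$ only, with respect to the standard basis. We have $\|Z^t\|\le d_a\|Z\|$. If $Y$ and $Z$ share no space except $W_a$, then $(YZ)^t=Z^tY^t$. Define $A\colon W_a\otimes V\to W_{a+1}$ and $B\colon W_a\otimes V\to W_{a-1}$ by $A=\sum c_i^\dagger\otimes\langle i|$ and $B=\sum c_i\otimes\langle i|$. The anticommutation relations give
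\begin{gather}\label{AB}
R(u)=u-m+A^\dagger A,\quad AA^\dagger=a+1,\qquad R(u)^t=u-b-B^\dagger B,\quad BB^\dagger=N-a+1.
\end{gather}
Thus, for $0<a<N$, the eigenvalues of $R(u)$ are $u\pm m$, and those of $R(u)^t$ are $u-b$ and $u-N+b$. We identify $W_{a+1}$ with the image of the projector $\Pi=A^\dagger A/(a+1)$ by means of the isometry $A^\dagger/\sqrt{a+1}$.

Let $\Sigma$ be the strip $0\le\Re u\le N/2$, and write $x=2\Re u/N$ for $u\in\Sigma$. Set
\begin{gather}\label{kappa}
\kappa_a(u)=N\,\frac{\Gamma\big(1+\frac{u-b}N\big)\Gamma\big(1+\frac{m-u}N\big)}{\Gamma\big(1-\frac{u+b}N\big)\Gamma\big(\frac{m+u}N\big)},\qquad L^{(a)}(u)=\frac{R^{(a)}(u)}{\kappa_a(u)}.
\end{gather}
The operator $L(u)$ is bounded and holomorphic on $\Sigma$. It is unitary on the left boundary line, and $L(u)^t$ is unitary on the right one (Lemma~\ref{L-kappa}). We shall also need
\begin{gather*}
\chi(u)=\frac{\kappa_1'(u)}{\kappa_1(u)},\qquad \en=-\chi(0)=1-\frac2N\Big(\psi(1)-\psi\big(\tfrac1N\big)\Big),\qquad \psi=\frac{\Gamma'}{\Gamma}.
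\end{gather*}
Let $L_j(u)$ act in $W_a$ and at the site $j$. The monodromy matrices are
\begin{gather*}
T^{(a)}_{p,q}(u)=L_{p+1}(u)\cdots L_q(u),\qquad T^{(a)}_M(u)=T^{(a)}_{0,M}(u).
\end{gather*}
We write $S$ instead of $T^{(1)}$ when the auxiliary space is a separate copy of $V$.

Let $Y$, $Z$ be matrices over $\cA$ and $\omega$ a state. We define $\langle Y,Z\rangle_\omega$ by applying $\omega$ and the normalized matrix trace to $Y^\dagger Z$. The corresponding seminorm satisfies $\|Z^t\|_\omega=\|Z\|_\omega$ and $\|YZ\|_\omega\le\|Y\|\,\|Z\|_\omega$. If $Y$ is a numerical matrix, then also $\|ZY\|_\omega\le\|Y\|\,\|Z\|_\omega$.

\subsection{Inhomogeneities}

As in \cite{H16}, a bar denotes a set of variables. Throughout, $\bv=\{v_1,\dots,v_r\}$ is an ordered set of \emph{purely imaginary} numbers, and $\bv_j=\bv\setminus\{v_j\}$. Each $v_j$ comes with its own copy $V_j$ of $V$, while $W_a$ has the label $0$. We put
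\begin{gather*}
R_{0j}=R^{(a)}(u-v_j),\qquad R_{ij}=v_i-v_j-P_{ij},\qquad \bR=\bR(u|\bv)=R_{01}\cdots R_{0r}.
\end{gather*}
The maps $A$ and $B$ acting on $W_a\otimes V_j$ are denoted by $A_j$ and $B_j$.

\section{The ground state and its density matrices}\label{S-Res}

\begin{Theorem}\label{T-GS}
The Hamiltonian $\cH$ has exactly one ground state $\omega$. It is pure, translation invariant and $SU(N)$-invariant, and $\omega(h_j)=\en$. For every local $X\in\cA_+$,
\begin{gather}\label{CTM}
\omega(X)=\lim_{M\to\infty}\frac{\tr\big(e^{-NK_M}X\big)}{\tr e^{-NK_M}}.
\end{gather}
\end{Theorem}

In particular, the correlation functions of finite chains have a thermodynamic limit, which does not depend on the boundary conditions.

\subsection{Recursion over the number of sites}

For pairwise distinct $v_j$ we define operators $H^{(a)}(u|\bv)$ on $W_a\otimes V_1\otimes\dots\otimes V_r$ by induction over $r$. They are meromorphic in $u$. With each $H$ we associate
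\begin{gather}\label{DG}
D=\bR H,\qquad G=\bR^tH^t.
\end{gather}
\begin{itemize}
\item \emph{Initial and boundary values.} We set $H^{(a)}(u|\varnothing)=1/d_a$. For $r\ge1$ we identify $W_1$ with $V_1$ and set
\begin{gather}\label{bound}
D^{(0)}(u|\bv)=D^{(N)}(u|\bv)=\rho(\bv),\qquad \rho(\bv)=D^{(1)}(v_1|\bv_1).
\end{gather}

\item \emph{Poles.} For $0<a<N$ the poles of $H^{(a)}(u|\bv)$ are simple and belong to the set
\begin{gather}\label{poles}
v_j-m-kN,\qquad v_j+N+m+kN,\qquad v_j+N-b+kN,\qquad v_j-N+b-kN,
\end{gather}
where $1\le j\le r$ and $k=0,1,\dots$. The residue at a point $p$ is denoted by $H_p$.

\item \emph{First residues.} Let $U_j=R_{j-1,j}\cdots R_{1j}$ and $\tilde U_j=R_{j,j+1}\cdots R_{jr}$. At $p=v_j-m$,
\begin{gather}\label{res1}
H_p=\frac1{a+1}\,U_j\,\bR(p|\bv_j)^{-1}A_j^\dagger\, D^{(a+1)}\big(v_j+\tfrac a2\big|\bv_j\big)^\dagger A_j\,U_j^{-1}.
\end{gather}
At $p=v_j+N-b$,
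\begin{gather}\label{res2}
H_p^t=\frac1{N-a+1}\,\tilde U_j\big(\bR(p|\bv_j)^t\big)^{-1}B_j^\dagger\, G^{(a-1)}\big(v_j+\tfrac a2\big|\bv_j\big)^\dagger B_j\,\tilde U_j^{-1}.
\end{gather}

\item \emph{Other residues.} With $\bR(p)=\bR(p|\bv)$, they are found successively from
\begin{gather}\label{res3}
\begin{aligned}
H_p&=-\bR(p)^{-1}\big(\bR(-p^*)H_{-p^*}\big)^\dagger, &&\Re p<-m,\\
H_p^t&=-\big(\bR(p)^t\big)^{-1}\big(\bR(N-p^*)^tH^t_{N-p^*}\big)^\dagger,\qquad &&\Re p>N-b.
\end{aligned}
\end{gather}

\item \emph{Summation.} For $r\ge1$ and $0<a<N$,
\begin{gather}\label{ML}
H^{(a)}(u|\bv)=\lim_{\epsilon\to+0}\sum_p\frac{H_p}{(u-p)\cosh\epsilon p}.
\end{gather}
The sum runs over the points \eqref{poles}.
\end{itemize}

\begin{Theorem}\label{T-Rec}
The series in \eqref{ML} converge absolutely and the limits exist. The matrix $\rho(\bv)$ extends continuously to coinciding $v_j$, and
\begin{gather*}
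\omega(X)=\tr\big(\rho(0,\dots,0)X\big)\qquad\text{for all }X\in\cA_r.
\end{gather*}
\end{Theorem}

Thus every correlation function on $r$ consecutive sites is the homogeneous limit of an $(r-1)$-fold iterated series with explicit rational terms.

\subsection{Functional equations}

On the left boundary of $\Sigma$, the matrix $D^{(a)}$ describes $r$ inhomogeneous sites together with one site of type $W_a$. On the right boundary, $G^{(a)}$ plays the same role for the dual of $W_a$.

\begin{Theorem}\label{T-FE}
For $0<a<N$ the functions $H^{(a)}$ extend to arbitrary imaginary $\bv$. They are holomorphic in $u$ on $\Sigma$, where $H=O(|u|^{-r})$, and satisfy the following relations.
\begin{itemize}\itemsep=0pt
\item Reflections:
\begin{gather}\label{refl}
D(u)=D(-u^*)^\dagger,\qquad G(u)=G(N-u^*)^\dagger.
\end{gather}
\item Exchange of two neighbouring spaces together with their parameters:
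\begin{gather}\label{exch}
H_{\dots ij\dots}=R_{ij}H_{\dots ji\dots}R_{ij}^{-1}.
\end{gather}
\item Reductions:
\begin{gather}
\tr_r(R_{0r}H)=H(u|\bv_r),\qquad \tr_1(HR_{01})=H(u|\bv_1),\label{red}\\
\tr_0\big(\bR H^{(1)}\big)=\tr_0\big(H^{(1)}\bR\big)=\rho(\bv).\label{red0}
\end{gather}
\item Fusion:
\begin{gather}
D^{(a)}(v_1+m_a|\bv)\,A_1^\dagger=A_1^\dagger\, D^{(a+1)}\big(v_1+\tfrac a2\big|\bv_1\big),\label{fus1}\\
G^{(a)}(v_r+b_a|\bv)\,B_r^\dagger=B_r^\dagger\, G^{(a-1)}\big(v_r+\tfrac a2\big|\bv_r\big).\label{fus2}
\end{gather}
\end{itemize}
\end{Theorem}

The composition of the two reflections is a linear difference equation of reduced qKZ type, with step $N$.

\section{Two and three sites}\label{S-Ex}

The recursion shows that $H$ depends only on the differences $u-v_j$. For $a=r=1$ we have $\tr H(u|v)=\chi(u-v)$; see \eqref{two} below.

Let $a=1$, $r=2$, and write $[Y]=\tr(HY)$. The reductions \eqref{red}, \eqref{red0} give
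\begin{gather*}
[R_{02}]=\chi(u-v_1),\qquad [R_{01}]=\chi(u-v_2),\qquad [\bR]=1,\qquad [P_{12}\bR]=[\bR P_{12}]=\tr(\rho P_{12}).
\end{gather*}
These five equations express the values on all six permutations through $\eta=[1]$. In the limit $\bv\to0$ we get
\begin{gather*}
[P_{01}]=[P_{02}]=u\eta-\chi,\qquad [P_{01}P_{02}]=u^2\eta-2u\chi+1,\\
[P_{02}P_{01}]=[P_{01}P_{02}]+\eta+\chi',\qquad u^2[P_{12}]=\en+\chi+u\chi'+2u[P_{01}P_{02}].
\end{gather*}
At $u=0$ we have $\bR=P_{01}P_{02}$, so that $\omega(h_1h_2h_1)=[P_{12}]$ and $\omega(h_1h_2)=\eta(0)$. Using $\chi'(0)=-1$ we find the exchange of second neighbours:
\begin{gather}\label{P13}
\omega(h_1h_2h_1)=4\en+\tfrac32\chi''(0)=4\en-3+\frac6{N^3}\Big(\zeta\big(3,\tfrac1N\big)-\zeta(3)\Big).
\end{gather}

To find $\eta(0)$, put $w(u)=(u^2-1)\chi-u$ and $F(u)=\tr(GP_{01}^t)$. Substitution gives
\begin{gather*}
[P_{01}P_{02}\bR]=[P_{02}P_{01}\bR]-w'=(u^2-1)^2\eta+(3u-2u^3)\chi+u^2-1-(\en+\chi)/u,\\
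F=-Nu^2\eta+(u^2+Nu-1)\chi-u-u\chi'.
\end{gather*}
By the first reflection, the two brackets are complex conjugate at $u=is$. This fixes $\Im\eta(is)$. The second reflection then becomes $F(N+is)-F(is)=i\Phi(s)$, where
\begin{gather*}
\Phi(s)=-\frac{s}{(1+s^2)^2}\Big(N\big(s\tfrac{d}{ds}+2s^2\big)w(is)-2N\en+2-2s^2\Big).
\end{gather*}
We integrate $F''(z)\cot\frac{\pi(z-u)}N$ around the strip $0\le\Re z\le N$ and let $u\to0$. This gives $F''(0)$, and hence
\begin{gather}\label{cyc}
\omega(h_1h_2)=-1+\frac{3\en-\omega(h_1h_2h_1)}N+\frac1{2N^2}\int_0^\infty\Phi''(s)\coth\frac{\pi s}N\,ds.
\end{gather}
Together with $\omega(h_1)=\en$, these formulas determine the three-site density matrix for all $N$. For $N=2$, formula \eqref{P13} is Takahashi's value $1-8\log2+\frac92\zeta(3)$ \cite{Tak}. For $N=3$, formula \eqref{cyc} gives approximately $0.191$, in agreement with \cite{BHN,RK}.

\section{Proof of the existence of a state with energy $\en$}\label{S-Min}

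Let $\cG$ be the set of translation invariant states with $\omega(h_1)=\en$. In this section we show that $\cG$ is nonempty and that no translation invariant state has smaller energy.

\subsection{Bounds for the monodromy matrix}

\begin{Lemma}\label{L-3}
Let $Z(u)$ be obtained from $T_M(u)$ by replacing $k\ge0$ disjoint blocks of consecutive $L$-operators with constant operators $Y_1,\dots,Y_k$, each acting in $W_a$ and at the sites of its block. Then for every state $\omega$ and $u\in\Sigma$,
\begin{gather*}
\|Z(u)\|_\omega\le\prod_{i=1}^k\|Y_i\|^{1-x}\|Y_i^t\|^x,\qquad \|T_M(u)\|\le d^x,\qquad \|T_M(u)^t\|\le d^{1-x}.
\end{gather*}
\end{Lemma}

\begin{proof}
On the left boundary $\|Z\|_\omega\le\prod\|Y_i\|$ by unitarity. The matrix $Z^t$ is the product of the transposed factors in reverse order. So on the right boundary $\|Z\|_\omega=\|Z^t\|_\omega\le\prod\|Y_i^t\|$. Now apply Hadamard's three lines theorem. The other two bounds follow in the same way from $\|Z^t\|\le d\|Z\|$.
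\end{proof}

\begin{Lemma}\label{L-en}
We have $h_1+\dots+h_{M-1}\ge M\en-1/N$. If $\omega\in\cG$, then there is an interior point $u_0$ of $\Sigma$ such that $\|S_M(u_0)\|_\omega\ge1/2$ for all $M$.
\end{Lemma}

\begin{proof}
For any state, $g(u)=\langle S_M(0),S_M(u)\rangle_\omega$ satisfies $g(0)=1$ and $|g|\le1$ on $\Sigma$. Since $L(0)=-P$ and $L(0)^{-1}L'(0)=\en-P$,
\begin{gather*}
g'(0)=M\en-\omega(h_1+\dots+h_{M-1})-1/N.
\end{gather*}
This number cannot be positive, which proves the first claim. For $\omega\in\cG$ it equals $\en-1/N$ for all $M$. Take a small $u_0>0$ and apply Harnack's inequality to $1-\Re g\ge0$ in the disc $|u-u_0|<u_0$. It gives $1-\Re g(u_0)\le2u_0|g'(0)|\le1/2$.
\end{proof}

Hence $\cG$ is a closed face of the simplex in (F2), and its extreme points are ergodic.

\subsection{Absorption of an auxiliary space}

Let $\partial_jS$ be the monodromy matrix in which only the factor $L_j$ is differentiated. Sutherland's identity (Lemma~\ref{L-R}) reads
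\begin{gather}\label{Suth}
[h_j,S]=\partial_jS-\partial_{j+1}S.
\end{gather}
For $E\in\End V$ we denote by $E_{(1)}$ the same matrix at the site $1$.

\begin{Lemma}\label{L-iota}
The norm limit $\sigma_s(X)=\lim e^{isK_M}Xe^{-isK_M}$ exists on $\cA_+$, locally uniformly in $s\in\mathbb{R}$. There is an open neighbourhood $\cN\subset\{|\Re v|<1/2\}$ of the imaginary axis such that, for local $Z\in\End V\otimes\cA_+$, the limit
\begin{gather}\label{iota}
\iota_v(Z)=\lim_{M\to\infty}S_M(v)^{-1}ZS_M(v)
\end{gather}
exists locally uniformly in $\cN$ and acts trivially in $V$. Moreover:
\begin{itemize}\itemsep=0pt
\item[\rm(i)] for imaginary $v$ the limit exists for all $Z$ and is a unital $*$-homomorphism into $\cA_+$;
\item[\rm(ii)] $\iota_{is}(E)=\sigma_s(E_{(1)})$ and $\iota_0(E\otimes X)=E_{(1)}\tau(X)$;
\item[\rm(iii)] $\iota_v(X)\to X$ as $v\to i\infty$, for local $X\in\cA_+$;
\item[\rm(iv)] for $Z\in\End V\otimes\cA_n$ and small $v$, the error in \eqref{iota} is at most $C_Z(C|v|)^{M-n}$.
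\end{itemize}
\end{Lemma}

\begin{proof}
We use an estimate of Lieb--Robinson type \cite{LR}. Let $X\in\cA_n$ and $\sigma^M_s(X)=e^{isK_M}Xe^{-isK_M}$, and put $\Delta_M(s)=\|\sigma_s^{M+1}(X)-\sigma_s^M(X)\|$. For $M>n$, add to $K_M$ a Hermitian term of norm at most $M$, possibly time dependent, which couples the site $M$ to one more space. This term commutes with $\sigma_s^{M-1}(X)$. By Duhamel's formula, it changes the evolution of $X$ during a time $s>0$ by at most $2M\int_0^s\Delta_{M-1}$. Negative times are treated in the same way. Taking the term $Mh_M$ and iterating from $\Delta_n\le2\|X\|$, we obtain
\begin{gather*}
\Delta_M(s)\le2\|X\|\binom Mn(2|s|)^{M-n}.
\end{gather*}
The same bound then holds for the change caused by any such term. So for times up to $1/4$, all these evolutions converge on $\cA_+$ to one limit $\sigma_s$. They are isometric, and by composition the same is true for all times.

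Multiply \eqref{Suth} by $j$ and sum over $j<M$. We get $S_M'=[K_M,S_M]+MS_ML_M^{-1}L_M'$. Therefore $E(s)=S_M(is)^{-1}ES_M(is)$ obeys
\begin{gather*}
\frac{d}{ds}E(s)=i\Big[K_M+\frac{M}{1+s^2}P,\;E(s)\Big],\qquad E(0)=E_{(1)},
\end{gather*}
where $P$ permutes the site $M$ and the auxiliary space. By the first step, $E(s)\to\sigma_s(E_{(1)})$.

Put $Z^\circ=Z-N^{-1}\tr_VZ$ and $\theta_l(v)=\sum_{i,k}\|(S_l^{-1}E_{ik}S_l)^\circ\|$. Let $Z\in\End V\otimes\cA_p$. Conjugation by $S_{p,p+l}$ fixes $Z-Z^\circ$ and commutes with the entries of $Z^\circ$. Hence
\begin{gather*}
\big\|\big(S_{p,p+l}^{-1}ZS_{p,p+l}\big)^\circ\big\|\le\theta_l(v)\|Z^\circ\|,
\end{gather*}
and conjugation by $L_{p+1}$ changes $Z$ by $O(\|Z^\circ\|)$. We have shown that $\theta_l(v)\to0$ for imaginary $v$. So every imaginary point has a neighbourhood in which $\theta_l\le1/2$ for some $l$, and there \eqref{iota} converges geometrically. Since $\theta_1(v)=O(v)$, we obtain (iv). Item (i) follows from unitarity, and the second formula in (ii) from $L(0)=-P$. Finally, for $X\in\cA_n$ and imaginary $v$ we have $\|\iota_v(X)-X\|\le\|S_n^{-1}XS_n-X\|$, which gives (iii).
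\end{proof}

If $Z$ also acts in further auxiliary spaces, then $\iota_v$ is applied to its entries.

\subsection{The Gibbs state of the corner Hamiltonian}

\begin{Lemma}\label{L-KMS}
Every limit point $\omega$ of the states on the right-hand side of \eqref{CTM} is the restriction to $\cA_+$ of a state in $\cG$. For imaginary $u$,
\begin{gather}\label{two}
\omega\big(\iota_u\big((u-P)^{-1}\big)\big)=\chi(u),
\end{gather}
where $P$ permutes the auxiliary space and the site $1$.
\end{Lemma}

\begin{proof}
For imaginary $u$, define a functional on $\End V\otimes\cA_n$ by $\Psi_u(E^t\otimes X)=\omega(\iota_u(E)X)$. By (F3) and Lemma~\ref{L-iota}, it has a bounded holomorphic extension to $0<\Re u<N$, continuous up to the boundary, and
\begin{gather}\label{KMS}
\Psi_{u+N}(Z)=\Psi_u(Z^\dagger)^*,\qquad \Re u=0.
\end{gather}
Let $\mathsf R=\kappa_1^nS_n$ be the polynomial monodromy matrix. We have $X=\iota_u(\mathsf RX\mathsf R^{-1})$ and $(E\mathsf RX)^t=\mathsf R^tE^tX$. Thus
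\begin{gather}\label{Psi}
\Psi_u(Z)=\omega\big(\iota_u\big((\mathsf R^tZ)^t\mathsf R^{-1}\big)\big),\qquad \Re u=0.
\end{gather}
Since $(u-P^t)(N-u-P^t)=u(N-u)$, the matrix $\mathsf R^t$ is invertible for $u\ne0,N$. For imaginary $u\neq0$, its inverse is proportional to $(\mathsf R(u+N)^t)^\dagger$.

Take $X=X^\dagger\in\cA_n$ and $f(u)=\Psi_u((\mathsf R^t)^{-1}X\mathsf R^t)$. On the imaginary axis $f(u)=\omega(\iota_u(X))$ is real and bounded, and \eqref{KMS} gives $f(u+N)=f(u)$. So $f$ extends to a periodic function with at most poles at $N\mathbb{Z}$. These are absent, because $f$ is bounded on the imaginary axis. The function is also bounded at infinity, hence constant. Comparing $u=0$ with $u\to i\infty$, we get $\omega(\tau(X))=\omega(X)$. Therefore $\omega$ extends to a translation invariant state.

Now let $n=1$ and $f(u)=\Psi_u((u-P^t)^{-1})$. On the imaginary axis this is the left-hand side of \eqref{two}. It equals $(u+\omega(\iota_u(P)))/(u^2-1)$, where $\omega(\iota_u(P))$ is real. Using \eqref{KMS} and
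\begin{gather*}
(N-u-P^t)^{-1}=(u-P^t)^{-1}+\frac1{N-u}-\frac1u,
\end{gather*}
we find
\begin{gather*}
f(u+N)-f(u)=\frac{2u}{1-u^2}+\frac1u+\frac1{u+N}.
\end{gather*}
By \eqref{inv}, $\chi$ satisfies the same equation. Both functions are holomorphic in $0<\Re u<N$, bounded on the imaginary axis, and vanish at infinity. As before, $f-\chi$ is constant, so $f=\chi$. At $u=0$ this says $\omega(h_1)=\en$.
\end{proof}

\section{Proof of the analytic continuation}\label{S-LLN}

In this section and the next one, $\omega$ is an ergodic state in $\cG$. For $Z\in\End W_a\otimes\cA_+$ we insert $k$ translates of $Z$ into the monodromy matrix and average over their positions:
\begin{gather}\label{ins}
T_M^{[k]}(u;Z)=\binom Mk^{-1}\sum_{0\le p_1<\dots<p_k<M}T_{0,p_1}\,\tau^{p_1}(Z)\,T_{p_1,p_2}\cdots\tau^{p_k}(Z)\,T_{p_k,M}.
\end{gather}
By Lemma~\ref{L-3}, this expression is bounded and continuous in $Z$, uniformly in $M$ and $u\in\Sigma$.

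\begin{Proposition}\label{P-LLN}
For $0<a<N$ there are linear functionals $\phi_u^{(a)}$ on $\End W_a\otimes\cA_+$, holomorphic in the interior of $\Sigma$, such that $\phi_u(1)=1$ and
\begin{gather}
\big\|T_M^{[k]}(u;Z)-\phi_u(Z)^kT_M(u)\big\|_\omega\to0\qquad\text{for all }k\text{ and }Z,\label{LLN}\\
|\phi_u(Z)|\le\|ZT_n(u)\|^{1-x}\,\|(ZT_n(u))^t\|^x\qquad\text{for }Z\in\End W_a\otimes\cA_n.\label{star}
\end{gather}
Put $\phi^{(0)}_u=\phi^{(N)}_u=\omega$. Then for $0\le a<N$ and local $Z\in\End(W_a\otimes V)\otimes\cA_+$,
\begin{gather}\label{phifus}
\phi^{(a)}_{v+m_a}\big(\iota_v(\Pi Z)\big)=\phi^{(a+1)}_{v+a/2}(\Pi Z\Pi).
\end{gather}
Here $v\in\cN$, with $\Re v>0$ if $a<N-1$ and $\Re v<0$ if $a=N-1$.
\end{Proposition}

Note that \eqref{star} and Lemma~\ref{L-3} imply
\begin{gather}\label{star2}
|\phi_u(Z)|\le d^{2x}\|Z\|,\qquad |\phi_u(Z)|\le d^{1-x}\|(ZT_n(u))^t\|.
\end{gather}
The proof is an induction over $a$. It uses the product $\bT_M=S_M(v)T_M^{(a)}(v+m_a)$, which is a monodromy matrix with auxiliary space $W_a\otimes V$. By \eqref{kfus} and \eqref{Rfus}, its $L$-operators preserve the image of $\Pi$ and act there as $L^{(a+1)}(v+a/2)$.

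\subsection{The monodromy matrix does not vanish}

We claim that for $0<a<N$ the interior points where $\|T^{(a)}_M(u)\|_\omega\to0$ form a discrete set. The functions $T_M$ are holomorphic and uniformly bounded. By Vitali's theorem it is enough to find one interior point where they do not tend to zero. For $a=1$ this is Lemma~\ref{L-en}.

Let $1\le a\le N-2$ and let $v$ be imaginary. Then $S_M(v)$ is unitary, and $\tr_V\Pi$ is a positive multiple of the identity. Computing $\|\bT_M\Pi\|_\omega$ in two ways, we obtain
\begin{gather*}
\big\|T_M^{(a+1)}(v+a/2)\big\|_\omega=\big\|T_M^{(a)}(v+m_a)\big\|_\omega.
\end{gather*}
Both arguments are interior points, so the claim passes from $a$ to $a+1$. In particular, \eqref{LLN} determines the holomorphic family $\phi_u$ uniquely.

\subsection{Induction over $a$}

For $a=0$ we have $T_M=1$. If $Z$ is local, then \eqref{ins} differs by $O(1/M)$ from the $k$th power of $M^{-1}\sum_p\tau^p(Z)$. So \eqref{LLN} holds with $\phi_u=\omega$ by (F2).

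Assume \eqref{LLN} for some $a<N$. Let $Z$ be as in \eqref{phifus}, and define $\bT_M^{[k]}(\Pi Z)$ by \eqref{ins}. In each term we move the factors of $S$ to the left. The term becomes
\begin{gather*}
S_M\,T_{0,p_1}\tilde Z_1T_{p_1,p_2}\cdots\tilde Z_kT_{p_k,M},\qquad \tilde Z_i=S_{p_i,M}^{-1}\tau^{p_i}(\Pi Z)S_{p_i,M}.
\end{gather*}
By Lemma~\ref{L-iota}, the operators $\tilde Z_i$ are uniformly bounded, and they approach $\tau^{p_i}(\iota_v(\Pi Z))$ as $M-p_i\to\infty$. Hence, in the operator norm,
\begin{gather}\label{move}
S_M^{-1}\bT_M^{[k]}(\Pi Z)=T_M^{[k]}\big(v+m_a;\iota_v(\Pi Z)\big)+o(1).
\end{gather}
Denote the left-hand side of \eqref{phifus} by $\alpha$. It is continuous in $v$.

\emph{The case $a<N-1$.} Here $\Re v>0$, so the matrices $S_M(v)$ are uniformly bounded. Then \eqref{move} and \eqref{LLN} give $\|\bT_M^{[k]}(\Pi Z)-\alpha^k\bT_M\|_\omega\to0$. We multiply by $\Pi$ on the right and, from now on, write $T$ for $T^{(a+1)}$. The result is
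\begin{gather}\label{seed}
\big\|T_M^{[k]}(u;\Pi Z\Pi)-\alpha^kT_M(u)\big\|_\omega\to0,\qquad u=v+a/2.
\end{gather}
These points $u$ fill an open subset of $\Sigma$.

Choose an interior point $u_0$ and a subsequence along which $\|T_M(u_0)\|_\omega$ has a positive limit. By Montel's theorem and a diagonal argument, we may assume that the limits
\begin{gather*}
g_k(u;Y)=\lim\big\langle T_M(u_0),T_M^{[k]}(u;Y)\big\rangle_\omega
\end{gather*}
exist for all $k\ge0$ and all local $Y\in\End W_{a+1}\otimes\cA_+$. They are holomorphic in the interior of $\Sigma$, and $g_0(u_0)\ne0$. Define $\phi_u(Y)=g_1(u;Y)/g_0(u)$, which is linear in $Y$ and equals $1$ at $Y=1$.

By \eqref{seed}, we have \eqref{phifus} and $g_k=\phi_u(Y)^kg_0$ on an open set. The last identity then holds everywhere. Since all the $g_k$ are holomorphic, $\phi_u(Y)$ has no poles. Vitali's theorem now extends \eqref{seed} to the whole interior, which is \eqref{LLN} for local $Y$.

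Let $Y\in\End W_{a+1}\otimes\cA_n$ and fix $u$. In all but a fraction $O(1/M)$ of the terms in \eqref{ins}, the numbers $p_1,\dots,p_k,M$ are at least $n$ apart. Such a term has the form described in Lemma~\ref{L-3}, where the constant operators are translates of $YT_n(u)$. Therefore
\begin{gather*}
|\phi_u(Y)|^k|g_0(u)|\le\big(\|YT_n(u)\|^{1-x}\|(YT_n(u))^t\|^x\big)^k.
\end{gather*}
Taking $k$th roots and letting $k\to\infty$, we get \eqref{star} where $g_0\ne0$, and by continuity everywhere. By \eqref{star2}, the functional $\phi_u$ and the relation \eqref{LLN} extend to nonlocal $Y$.

\emph{The case $a=N-1$.} Only \eqref{phifus} remains to be proved. The projector $\Pi$ has rank one, so $\Pi Z\Pi=\Pi\otimes X$ with $X\in\cA_+$. Since $L^{(N)}$ is a scalar, $\bT_M^{[1]}(\Pi Z)\Pi=\bT_M\Pi\,M^{-1}\sum_p\tau^p(X)$. We substitute this into \eqref{move} and use \eqref{LLN} and (F2). This gives
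\begin{gather*}
|\alpha-\omega(X)|\;\big\|T_M^{(N-1)}(v+N/2)\big\|_\omega\to0.
\end{gather*}
Thus $\alpha=\omega(X)$ outside a discrete set, and by continuity everywhere. Proposition~\ref{P-LLN} is proved.

\section{Proofs of the functional equations and of the recursion}\label{S-FE}

For arbitrary imaginary $\bv$, let $\bS_n=S_n(v_r)\cdots S_n(v_1)$, where $S_n(v_j)$ has the auxiliary space $V_j$. Put
\begin{gather*}
\iota_{\bv}(Z)=\iota_{v_1}\circ\dots\circ\iota_{v_r}(Z)=\lim_{n\to\infty}\bS_n^{-1}Z\bS_n.
\end{gather*}
This $*$-homomorphism is pointwise continuous in $\bv$. At $\bv=0$ it identifies $V_j$ with the site $j$. We now \emph{define} matrices $\rho$ and $D^{(a)}$, $0\le a\le N$, by
\begin{gather}\label{defD}
\tr\big(\rho(\bv)Z\big)=\omega\big(\iota_{\bv}(Z)\big),\qquad \tr\big(D^{(a)}(u|\bv)Z\big)=\phi_u^{(a)}\big(\iota_{\bv}(Z)\big),
\end{gather}
and $H$, $G$ by \eqref{DG}. We shall prove Theorem~\ref{T-FE} for these matrices, and then show that they are the matrices of Section~\ref{S-Res}.

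\subsection{Reflections}

Let $0<a<N$. The Yang--Baxter equation gives $\bR T_n\bS_n=\bS_nT_n\bR$. Take a numerical matrix $Y$, and let $Z_n$ be the normalized trace of $\bS_n^{-1}Y\bR^{-1}\bS_n$ over $V_1,\dots,V_r$. Then $\phi_u(Z_n)\to\tr(HY)$. Moreover, $Z_nT_n\bR=\bS_n^{-1}YT_n\bS_n+o(1)$, and after transposition
\begin{gather*}
\bR^t(Z_nT_n)^t=\bS_n^{-1}T_n^tY^t\bS_n+o(1).
\end{gather*}
From \eqref{star2} and Lemma~\ref{L-3} we obtain
\begin{gather}\label{Hb}
|\tr(DY)|\le d^{2x}\|Y\|,\qquad |\tr(HY)|\le d^{2(1-x)}\big\|(\bR^t)^{-1}\big\|\,\|Y^t\|.
\end{gather}
In $\Sigma$, the matrix $\bR$ degenerates only on $\Re u=m$, and $\bR^t$ only on $\Re u=b$. These lines are different, so $H$ is bounded and holomorphic in the interior. The first bound also gives $H=O(|u|^{-r})$.

We have $\tr D=\tr G=1$ and $\tr(GZ)=\tr(H(Z\bR^t)^t)$. On the right boundary, $\bR^t$ is a nonzero multiple of a unitary matrix. So by \eqref{Hb}, the trace norm of $D$ tends to $1$ at the left boundary, and that of $G$ tends to $1$ at the right boundary. A matrix with trace $1$ and trace norm $1$ is positive. Hence $D-D^\dagger$ and $G-G^\dagger$ tend to zero at the respective lines.

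By the Schwarz reflection principle, $H$ is holomorphic on the closed strip and \eqref{refl} holds. Repeated reflections continue it meromorphically to $\mathbb{C}$. The case $\bv=0$, together with \eqref{star2}, shows that $\phi_u$ extends weak-$*$ continuously to the closed strip.

We note a consequence of the same reflection principle and Liouville's theorem. \emph{A bounded holomorphic matrix on $\Sigma$ which is Hermitian on both boundary lines is constant.} In particular, $H^{(a)}(u|\varnothing)$ does not depend on $u$.

\subsection{Exchange, first fusion relation and reductions}

The Yang--Baxter equation shows that conjugation by $R_{ij}$ exchanges two neighbouring factors both in $\bS_n$ and in $\bR$. This proves \eqref{exch} for $D$ and for $H$.

By continuity, \eqref{phifus} holds for imaginary $v$, and then for all $Z$. We apply it with $v=v_1$ to operators of the form $\iota_{\bv_1}(Z)$. This gives \eqref{fus1} for $0\le a<N$. The case $a=0$ is \eqref{bound}.

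The first reduction in \eqref{red} says that $\tr_rD=D(u|\bv_r)$, which is clear from \eqref{defD}. Next,
\begin{gather*}
\tr_0(\bR H)=\tr_0D=\tr_0G,\qquad \tr_0(H\bR)=\tr_0\big(\bR^{-1}D\bR\big)=\tr_0\big((\bR^t)^{-1}G\bR^t\big).
\end{gather*}
Both matrices are bounded, and Hermitian on both boundary lines. So they are constant, and they agree at infinity. For $a=1$ and $u=0$, the first one represents the state $\omega\circ\tau\circ\iota_{\bv}$ by \eqref{bound}. This proves \eqref{red0}.

For generic $u$, the second reduction in \eqref{red} is equivalent to
\begin{gather}\label{left}
\tr_1\big(R_{01}^{-1}D^{(a)}R_{01}\big)=D^{(a)}(u|\bv_1).
\end{gather}
For $a=0$ this follows from \eqref{bound} and \eqref{red0}. Assume it for some $a<N-1$. Put a new space $V_s$ with an imaginary parameter $v_s\ne v_1$ in front of $V_1$, and take $D^{(a)}$ at $u=v_s+m_a$. By \eqref{fus1} and \eqref{Rfus}, the left-hand side of \eqref{left} for $a+1$, at the point $v_s+a/2$, equals
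\begin{gather*}
\tr_1\big(R_{01}^{-1}R_{s1}^{-1}D^{(a)}_{s1\dots r}R_{s1}R_{01}\big)\Pi_{0s}
=\tr_1\big(R_{01}^{-1}D^{(a)}_{1s2\dots r}R_{01}\big)\Pi_{0s}=D^{(a)}_{s2\dots r}\Pi_{0s}.
\end{gather*}
By \eqref{fus1} this is $D^{(a+1)}(v_s+a/2|\bv_1)$. Thus \eqref{left} holds for $a+1$ on a line, and hence identically.

\subsection{Second fusion relation}

Let $u=v_r+b_a$. A prime will mark the objects related to $W_{a-1}$ and taken at the point $v_r+a/2=v_r+m_{a-1}$. Put
\begin{gather*}
\hat\bR=R_{01}\cdots R_{0,r-1},\qquad J_r=R_{r1}\cdots R_{r,r-1},\qquad \nu=\prod_{j<r}(v_r-v_j+1)\ne0.
\end{gather*}
Repeated use of \eqref{Rfus} gives $A_r\hat\bR'J_r=\nu\hat\bR A_r$. After transposition,
\begin{gather}\label{Bfus}
(\hat\bR')^tB_rJ_r=\nu B_r\hat\bR^t.
\end{gather}

Put a space $V_s$ with $v_s=v_r$ in front of $V_1$. Then $R'_{0s}=A_s^\dagger A_s$, and \eqref{fus1} for $a-1$ becomes
\begin{gather*}
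\bR H=A_s\hat\bR'R'_{0r}H'_{s1\dots r}A_s^\dagger.
\end{gather*}
Since $R_{sr}=-P_{sr}$, we have $R_{s1}\cdots R_{sr}=-P_{sr}J_r$, and \eqref{Rfus} gives $A_s\hat\bR'R'_{0r}P_{sr}J_r=-\nu\bR A_s$. The matrix $\bR$ is invertible at our point. Therefore
\begin{gather*}
X:=J_rH=-\nu A_sP_{sr}H'_{s1\dots r}A_s^\dagger.
\end{gather*}
Let $X_{ik}$ be the entries of $X$ in $V_r$. The definitions of $A$, $B$ and the two reductions \eqref{red} yield
\begin{gather*}
\big(B_rX^tB_r^\dagger\big)^t=\sum_{i,k}c_kX_{ik}c_i^\dagger=\tr_{sr}\big(P_{sr}A_s^\dagger XA_s\big)
=-\nu\tr_{sr}\big(R'_{0r}H'_{s1\dots r}R'_{0s}\big)=-\nu H'_{1\dots r-1}.
\end{gather*}
Finally, $R_{0r}^t=-B_r^\dagger B_r$, so by \eqref{Bfus}
\begin{gather*}
GB_r^\dagger=-B_r^\dagger B_r\hat\bR^tH^tB_r^\dagger=-\nu^{-1}B_r^\dagger(\hat\bR')^tB_rX^tB_r^\dagger=B_r^\dagger G'_{1\dots r-1}.
\end{gather*}
This is \eqref{fus2}.

\subsection{Recursion formula}

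Let $r\ge1$ and let the $v_j$ be distinct. We write the reflections as
\begin{gather}\label{cont}
H(u)=\bR(u)^{-1}D(-u^*)^\dagger,\qquad H(u)^t=\big(\bR(u)^t\big)^{-1}G(N-u^*)^\dagger.
\end{gather}
For $\Re u<0$, the first formula creates poles only at $v_j-m$. For $\Re u>N/2$, the second one creates poles only at $v_j+N-b$. All other poles are mirror images of these. This gives \eqref{poles} and \eqref{res3}.

By \eqref{AB}, the residue of $R_{01}^{-1}$ at $v_1-m$ is $A_1^\dagger A_1/(a+1)$, and the residue of $(R_{0r}^t)^{-1}$ at $v_r+N-b$ is $B_r^\dagger B_r/(N-a+1)$. Thus \eqref{fus1} gives \eqref{res1} for $j=1$, and \eqref{fus2} gives \eqref{res2} for $j=r$. The other values of $j$ follow from \eqref{exch}.

We have $\bR(u)=u^r(1+O(1/u))$. So each step in \eqref{cont} multiplies the Hilbert--Schmidt norm by $1+O(1/|u|)$, while two successive steps shift $u$ by $N$. Consequently the residues grow at most polynomially, and
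\begin{gather*}
\|H(z)\|\le C\,\frac{(1+|\Re z|)^C}{1+|\Im z|}
\end{gather*}
whenever $|\Im z|$ is large or $\Re z\in\pm\frac14+\mathbb{Z}$.

Integrate $H(z)/((z-u)\cosh\epsilon z)$ over the boundary of the rectangle $|\Re z|\le n+\frac14$, $|\Im z|\le\pi l/\epsilon$. The integral vanishes when first $n\to\infty$ and then $l\to\infty$ through integers. The zeros $z=i\pi(k+\frac12)/\epsilon$ of $\cosh\epsilon z$ contribute at most $C\epsilon\sum_k(k+\frac12)^{-2}$. Letting $\epsilon\to0$, we arrive at \eqref{ML}.

\subsection{Initial values}

It remains to find the constant matrices $H^{(a)}(u|\varnothing)$, $0\le a\le N$. The relations \eqref{bound}--\eqref{ML} are linear over $\mathbb{R}$ and do not depend on $\omega$. Suppose that a real linear combination of the initial values of several ergodic states in $\cG$ vanishes. Then the same combination of the matrices $\rho(\bv)$ vanishes for all $r$. Letting $\bv\to0$, we see that the combination of the states vanishes.

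Ergodic states are linearly independent, while the initial values lie in a space of finite dimension. Hence $\cG$ contains only finitely many ergodic states. The connected group $SU(N)$ permutes them continuously, so it fixes each of them. By \eqref{LLN}, the functionals $\phi_u$ are then invariant as well, and Schur's lemma gives $H^{(a)}(u|\varnothing)=1/d_a$.

So the matrices \eqref{defD} are those of Section~\ref{S-Res}, and $\cG$ has only one extreme point. Thus \emph{$\cG$ consists of a single state}. Theorems~\ref{T-Rec} and~\ref{T-FE} hold for this state, and so does \eqref{CTM} by Lemma~\ref{L-KMS}.

\section{Proof of the uniqueness of the ground state}\label{S-Uniq}

By (F1), it remains to show that every pure ground state $\omega$ belongs to $\cG$. The difficulty is translation invariance. We prove first that $\omega$ is stationary for all the higher Hamiltonians.

\subsection{Fluctuations of the energy}

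Let $\cH_I$ be the Hamiltonian of a finite interval $I$. Let $E_I$ be its lowest eigenvalue, $|0\rangle$ a corresponding unit eigenvector, and $\mathcal E=\cH_I-E_I$. Lemmas~\ref{L-en} and~\ref{L-KMS} give $E_I=\en|I|+O(1)$.

Apply the ground state inequality to $X_i=|0\rangle\langle i|\mathcal E^{1/2}$ and sum over an orthonormal basis $|i\rangle$ of the interval. Let $Y$ be the sum of the two bonds leaving $I$, so that $\|Y\|\le2$. We get
\begin{gather*}
\omega(\mathcal E^2)\le\sum_i\omega\big(X_i^\dagger YX_i\big)-\omega(\mathcal EY)\le4\,\omega(\mathcal E^2)^{1/2}.
\end{gather*}
Therefore
\begin{gather}\label{var0}
\sup_I\Big\|\sum_{j\in I}(h_j-\en)\Omega\Big\|<\infty.
\end{gather}

\subsection{Fluctuations of the higher charges}

For local $X$ and $v\in\cN$, Lemma~\ref{L-iota} allows us to define
\begin{gather*}
\gamma_v(X)=\lim_{M\to\infty}S^{-1}XS,\qquad q_j(v)=\lim_{M\to\infty}S^{-1}\partial_jS,\qquad S=S_{-M,M}(v).
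\end{gather*}
These functions are holomorphic. By item (iv) of that lemma, their Taylor coefficients at $v=0$ are local. Write $q_j(v)=\sum_nq_{n,j}v^n$. Then $q_{0,j}=\en-h_j$, and unitarity gives $q_{n,j}^\dagger=(-1)^nq_{n,j}$. From \eqref{Suth} and the definitions we have, as power series,
\begin{gather}\label{flow}
\gamma_v(h_j)-h_j=q_j(v)-q_{j+1}(v),\qquad \frac{d}{dv}\gamma_v(X)=\sum_j[\gamma_v(X),q_j(v)].
\end{gather}

\begin{Lemma}\label{L-var}
For every $n$, the vectors $\sum_{j\in I}q_{n,j}\Omega$ are bounded uniformly in the interval $I$. There is a local operator $J$ such that $[\cH,q_{n,j}]=\tau^j(J)-\tau^{j+1}(J)$.
\end{Lemma}

\begin{proof}
Close an interval $I$ of large length $M$ into a ring, and let $\cT(v)=\tr_VS_M(v)$ be its transfer matrix. We have $\cT(-v^*)^\dagger=\tr_VS_M(v)^{-1}$. By the $RTT$ relation, all the transfer matrices and their adjoints commute. Cyclicity of the trace and Lemma~\ref{L-iota}(iv) show that, for $n<M-1$, the $n$th Taylor coefficient $Q_n$ of $\cT^{-1}\cT'$ is the sum of the $q_{n,j}$ around the ring. It differs from $\sum_{j\in I}q_{n,j}$ by an operator bounded uniformly in $M$.

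Since $[Q_0,Q_n]=0$, the translates of $[\cH,q_{n,0}]$ sum to zero on every long ring. Expand this operator in products of traceless one-site basis matrices. Its constant term vanishes, and the coefficients of the translates of each product sum to zero. This gives $J$.

For $|v|\le\delta$ with $\delta$ small, Lemma~\ref{L-iota}(iv) also gives
\begin{gather*}
\cT(-v^*)^\dagger\cT(v)=\sum_{i,k}\tr_V\big(E_{ik}S_M^{-1}E_{ki}S_M\big)=1+O\big(2^{-M}\big).
\end{gather*}
Hence an eigenvalue $\Lambda(v)$ has no zeros in this disc. Put $\lambda(v)=\log(\Lambda(v)/\Lambda(0))$, where $|\Lambda(0)|=1$. It differs by $O(2^{-M})$ from $\mu(v)=\frac12(\lambda(v)-\lambda(-v^*)^*)$.

The real part of $\mu$ vanishes on the imaginary axis. So $\Re\mu(-i\delta e^{i\varphi})=\sum_n\mu_n\sin n\varphi$, where $|\mu_n|=\delta^n|\mu^{(n)}(0)|/n!$. By Lemma~\ref{L-3}, $C-\Re\mu\ge0$ for $0\le\varphi\le\pi$, with $C$ depending only on $N$. We integrate this nonnegative function against the inequality $|\sin n\varphi|\le n\sin\varphi$ and obtain
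\begin{gather*}
|\lambda^{(n)}(0)|\le C_n\big(|\lambda'(0)|+1\big).
\end{gather*}
The constants depend neither on $M$ nor on the eigenvalue. Thus $\|Q_n\Omega\|\le C_n'(\|Q_0\Omega\|+1)$, and we conclude by \eqref{var0}.
\end{proof}

\subsection{Induction over the charges}

We claim that for all $n$, all pure ground states $\omega$ and all local $X$,
\begin{gather}\label{stat}
\sum_j\omega\big([X,q_{n,j}]\big)=0.
\end{gather}
For $n=0$ this follows from $\cH_\omega\Omega=0$. Let $n\ge1$ and assume the claim for all smaller indices. By the second equation in \eqref{flow}, $\omega(\gamma_v(X))$ is constant up to $O(v^{n+1})$. The coefficient of $v^n$ in the first equation then shows that $\omega(q_{n,j})$ does not depend on $j$. By Lemma~\ref{L-var} it is zero.

This applies to every unit vector of $\ker\cH_\omega$, since such a vector defines a pure ground state. By polarization, $q_{n,j}\Omega$ is orthogonal to $\ker\cH_\omega$. Consider the bounded sequence
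\begin{gather*}
\xi_M=\sum_{|j|\le M}q_{n,j}\Omega,\qquad \cH_\omega\xi_M=\big(\tau^{-M}(J)-\tau^{M+1}(J)\big)\Omega,
\end{gather*}
and let $\xi$ be a weak limit point of it. Weak limit points of the operators in brackets commute with $\cA$. They are scalars, because the representation is irreducible. So $\cH_\omega\xi$ is proportional to $\Omega$. It is also orthogonal to $\Omega$, and therefore $\xi\in\ker\cH_\omega$. But $\xi$ is orthogonal to this kernel. Hence $\xi_M\to0$ weakly, which together with $q_{n,j}^\dagger=\pm q_{n,j}$ proves \eqref{stat}.

By \eqref{flow} and \eqref{stat}, the holomorphic function $\omega(\gamma_v(X))$ is constant near $v=0$, and hence on the whole imaginary axis. By Lemma~\ref{L-iota}, it equals $\omega(\tau(X))$ at $v=0$ and tends to $\omega(X)$ at infinity. So $\omega$ is translation invariant, and \eqref{var0} gives $\omega\in\cG$. This completes the proofs of Theorems~\ref{T-GS}--\ref{T-FE}.

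\section{Conclusion}

We have determined all the static correlation functions of the $\mathfrak{gl}(N)$-invariant chain at zero temperature and zero field, starting from the Hamiltonian alone. The answer is an iterated series. We do not reduce it to products of functions of one variable, as was done for $N=2$ in \cite{BJMST}; the results of \cite{RK} suggest that this is impossible in higher rank.

Two problems are not solved here. The first is the large distance asymptotics, which is not apparent from the recursion. The second is the case of unequal densities of the $N$ components, and the related case of $\mathfrak{gl}(m|n)$ chains such as the doped $t$-$J$ model. Our law of large numbers relies on the energy bound of Lemma~\ref{L-en} being attained, so these cases need an additional idea.

\appendix

\section{Identities for the $R$-matrices}

\begin{Lemma}\label{L-kappa}
The functions \eqref{kappa} satisfy
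\begin{gather}
\kappa_a(u)\kappa_a(-u)=m^2-u^2,\qquad \kappa_a(u)\kappa_a(N-u)=(u-b)(N-u-b),\label{inv}\\
\kappa_1(z)\kappa_a(z+m_a)=(z+1)\kappa_{a+1}(z+a/2).\label{kfus}
\end{gather}
The operator $L(u)$ is bounded and holomorphic on $\Sigma$. It is unitary for $\Re u=0$, and $L(u)^t$ is unitary for $\Re u=N/2$. Also $L^{(0)}=1$ and $L^{(N)}=-1$.
\end{Lemma}

\begin{proof}
The identities and the last claim follow from $\Gamma(z+1)=z\Gamma(z)$. On $\Sigma$ all the arguments in \eqref{kappa} have positive real parts, so $\kappa_a$ has neither zeros nor poles. Stirling's formula gives $|\kappa_a(u)|\sim|u|$. On the two boundary lines, the left-hand sides of \eqref{inv} are $|\kappa_a|^2$. By \eqref{AB}, the right-hand sides are the squared moduli of the eigenvalues of $R$ and of $R^t$, respectively.
\end{proof}

\begin{Lemma}\label{L-R}
On $W_a\otimes V_s\otimes V_j$, with the arguments shown explicitly, we have
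\begin{gather}
R_{0s}(u-z)R_{0j}(u)R_{sj}(z)=R_{sj}(z)R_{0j}(u)R_{0s}(u-z),\nonumber\\
\begin{aligned}
A_sR^{(a)}_{0j}(z+m_a)R_{sj}(z)&=(z+1)R^{(a+1)}_{0j}(z+a/2)A_s,\\
R_{sj}(z)R^{(a)}_{0j}(z+m_a)A_s^\dagger&=(z+1)A_s^\dagger R^{(a+1)}_{0j}(z+a/2).
\end{aligned}\label{Rfus}
\end{gather}
Moreover, \eqref{Suth} holds.
\end{Lemma}

\begin{proof}
The first relation is the standard Yang--Baxter equation \cite{KRS}. Let $Q=\sum c_i^\dagger c_k\otimes E_{ki}$ act in the spaces $0$ and $j$. The anticommutation relations give $A_s(Q+P_{sj})=QA_s$ and $A_sQP_{sj}=-A_sQ$. Hence
\begin{gather*}
A_s(z+1-Q)(z-P_{sj})=(z+1)(z-Q)A_s.
\end{gather*}
This is the first line of \eqref{Rfus}, and the second line is its adjoint for real $z$. Finally, the identity \eqref{Suth} of \cite{Sut70} reduces to
\begin{gather*}
[P_{12},(u-P_{01})(u-P_{02})]=P_{01}-P_{02},
\end{gather*}
because the derivatives of the normalization cancel.
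\end{proof}

\begin{thebibliography}{99}\itemsep=0pt\small

\bibitem{AM} Araki H., Matsui T., Ground states of the $XY$-model, \emph{Comm. Math. Phys.} \textbf{101} (1985), 213--245.

\bibitem{Bax} Baxter R.J., Exactly solved models in statistical mechanics, Academic Press, London, 1982.

\bibitem{BHN} Boos H., Hutsalyuk A., Nirov Kh.S., On the calculation of the correlation functions of the $\mathfrak{sl}_3$-model by means of the reduced qKZ equation, arXiv:1804.09756.

\bibitem{BJMST} Boos H., Jimbo M., Miwa T., Smirnov F., Takeyama Y., A recursion formula for the correlation functions of an inhomogeneous XXX model, hep-th/0405044.

\bibitem{BR} Bratteli O., Robinson D.W., Operator algebras and quantum statistical mechanics, Vols.~1 and~2, 2nd ed., Springer, 1987 and 1997.

\bibitem{DLM} Duminil-Copin H., Li J.-H., Manolescu I., Universality for the random-cluster model on isoradial graphs, \emph{Electron. J. Probab.} \textbf{23} (2018), no.~96.

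\bibitem{GLR} Gromov N., Levkovich-Maslyuk F., Ryan P., Determinant form of correlators in high rank integrable spin chains via separation of variables, arXiv:2011.08229.

\bibitem{H16} Hutsalyuk A., Liashyk A., Pakuliak S.Z., Ragoucy E., Slavnov N.A., Multiple actions of the monodromy matrix in $\mathfrak{gl}(2|1)$-invariant integrable models, \emph{SIGMA} \textbf{12} (2016), 099, arXiv:1605.06419.

\bibitem{H17} Hutsalyuk A., Liashyk A., Pakuliak S.Z., Ragoucy E., Slavnov N.A., Scalar products of Bethe vectors in the models with $\mathfrak{gl}(m|n)$ symmetry, arXiv:1704.08173.

\bibitem{H20} Hutsalyuk A., Liashyk A., Pakuliak S.Z., Ragoucy E., Slavnov N.A., Actions of the monodromy matrix elements onto $\mathfrak{gl}(m|n)$-invariant Bethe vectors, arXiv:2005.09249.

\bibitem{JMMN} Jimbo M., Miki K., Miwa T., Nakayashiki A., Correlation functions of the XXZ model for $\Delta<-1$, \emph{Phys. Lett.~A} \textbf{168} (1992), 256--263.

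\bibitem{JM} Jimbo M., Miwa T., Quantum KZ equation with $|q|=1$ and correlation functions of the XXZ model in the gapless regime, \emph{J.~Phys.~A} \textbf{29} (1996), 2923--2958.

\bibitem{JMN} Jimbo M., Miwa T., Nakayashiki A., Difference equations for the correlation functions of the eight-vertex model, \emph{J.~Phys.~A} \textbf{26} (1993), 2199--2209.

\bibitem{JB} J\"urgens H., Boos H., On the properties of the density matrix of the $\mathfrak{sl}_{n+1}$-invariant model, arXiv:2308.15439.

\bibitem{KMT} Kitanine N., Maillet J.M., Terras V., Correlation functions of the XXZ Heisenberg spin-$\frac12$ chain in a magnetic field, \emph{Nuclear Phys.~B} \textbf{567} (2000), 554--582.

\bibitem{KNR} Kl\"umper A., Nirov Kh.S., Razumov A.V., Reduced qKZ equation: general case, arXiv:1905.06014.

\bibitem{KY} Kojima T., Yamasita S., The critical $A^{(1)}_{n-1}$ chain, \emph{J.~Phys.~A} \textbf{34} (2001), 1181--1201.

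\bibitem{Koy} Koyama Y., Staggered polarization of vertex models with $U_q(\widehat{sl}(n))$-symmetry, \emph{Comm. Math. Phys.} \textbf{164} (1994), 277--291.

\bibitem{Koz} Kozlowski K.K., On condensation properties of Bethe roots associated with the XXZ chain, arXiv:1508.05741.

\bibitem{KRS} Kulish P.P., Reshetikhin N.Yu., Sklyanin E.K., Yang--Baxter equation and representation theory:~I, \emph{Lett. Math. Phys.} \textbf{5} (1981), 393--403.

\bibitem{LR} Lieb E.H., Robinson D.W., The finite group velocity of quantum spin systems, \emph{Comm. Math. Phys.} \textbf{28} (1972), 251--257.

\bibitem{Lus} L\"uscher M., Dynamical charges in the quantized renormalized massive Thirring model, \emph{Nuclear Phys.~B} \textbf{117} (1976), 475--492.

\bibitem{PRS} Pakuliak S., Ragoucy E., Slavnov N.A., Zero modes method and form factors in quantum integrable models, arXiv:1412.6037.

\bibitem{RK} Ribeiro G.A.P., Kl\"umper A., Correlation functions of the integrable $SU(n)$ spin chain, arXiv:1804.10169.

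\bibitem{Ryan} Ryan K., The spin-$1/2$ Heisenberg XXZ chain and the Lorentz mirror model with loop weight~2, arXiv:2608.21306.

\bibitem{Str} Stroganov Yu.G., A new calculation method for partition functions in some lattice models, \emph{Phys. Lett.~A} \textbf{74} (1979), 116--118.

\bibitem{Sut70} Sutherland B., Two-dimensional hydrogen bonded crystals without the ice rule, \emph{J.~Math. Phys.} \textbf{11} (1970), 3183--3186.

\bibitem{Sut75} Sutherland B., Model for a multicomponent quantum system, \emph{Phys. Rev.~B} \textbf{12} (1975), 3795--3805.

\bibitem{Tak} Takahashi M., Half-filled Hubbard model at low temperature, \emph{J.~Phys.~C} \textbf{10} (1977), 1289--1301.

\bibitem{Tet} Tetel'man M.G., Lorentz group for two-dimensional integrable lattice systems, \emph{Sov. Phys. JETP} \textbf{55} (1982), 306--310.

\bibitem{Tha} Thacker H.B., Corner transfer matrices and Lorentz invariance on a lattice, \emph{Phys.~D} \textbf{18} (1986), 348--359.

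\bibitem{Uim} Uimin G.V., One-dimensional problem for $S=1$ with modified antiferromagnetic Hamiltonian, \emph{JETP Lett.} \textbf{12} (1970), 225--228.

\end{thebibliography}
\end{document}
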